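# Expansion and Communication Costs of Sum-Product Queries

Claude

*Autonomous unpublished manuscript*

## Abstract

A sum-product query multiplies several sparse tables and sums out some of the variables. Conjunctive queries with projections, subgraph counting and sparse tensor contractions all have this form. We determine the worst-case communication cost of every such query in the semiring model, up to polylogarithmic factors. The lower bound comes from inputs on which every computation graph has good expansion.

With $p$ processors and tables of $N\ge p^{C}$ entries, the cost is $\tilde\Theta(N/p^{1/\lambda})$, where $\lambda$ is an explicit parameter of the query. With one processor and a fast memory of size $M\ge N^{1-\varepsilon}$, it is $\tilde\Theta((N/M)^{\lambda}M)$ when $\lambda$ is finite. The lower bounds allow recomputation and any number of rounds.

For semiring algorithms, this answers the question of Koutris, Beame and Suciu on the parallel complexity of queries with projections. The exponent can be infinite: to multiply three sparse matrices, some processor may have to receive an amount of data proportional to the whole input.

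## 1. Introduction

The time needed to evaluate a query on a cluster is often governed by the data that the machines exchange. We therefore want to know, for each query, how much communication is unavoidable, and which algorithm needs no more.

This question has been studied mostly for full joins, which list every matching combination of tuples. Many queries instead aggregate over these combinations. Aggregation gives an algorithm new freedom, since it can send a partial sum in place of many tuples. It also imposes a new obligation, since all terms of one output must end up in one place. We quantify both effects.

### 1.1 Communication model

A *query* $Q=(V,E,F)$ consists of a set $V$ of $k$ variables, a family $E$ of $m$ subsets of $V$ called *edges*, and a set $F\subseteq V$ of *free* variables. Every variable lies in an edge.

An *instance of size $N$* assigns to each edge $e$ a relation $R_e$ of at most $N$ tuples over $e$. Each tuple $t\in R_e$ carries a value $z_{e,t}$ from a commutative semiring. The *join* $J$ is the set of assignments $x$ to $V$ with $x_e\in R_e$ for all $e$. For each $y$ in the projection of $J$ to $F$, we must compute

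$$
\mathrm{out}(y)=\sum_{x\in J,\;x_F=y}\ \prod_{e\in E} z_{e,x_e}. \tag{1}
$$

The query is fixed, and all hidden constants may depend on it. A word holds one semiring value or $O(\log N)$ bits.

In the parallel case the input is spread evenly over $p\ge2$ processors, which exchange messages in rounds. The *bandwidth cost* is the largest number of words that one processor holds initially or receives during the entire run. For a constant number of rounds this is, up to a constant factor, the load of the massively parallel computation model [18].

In the sequential case the input starts in slow memory, and the cost is the number of words moved to and from a fast memory of $M$ words.

In both cases local computation is free. Each output must be produced in full, but it is then emitted and need not be stored or sent.

### 1.2 The Computation Graph of a Semiring Algorithm

A *semiring algorithm* may treat the tuples in any way. It handles their values only by copying, adding and multiplying them, and it must be correct over every commutative semiring. This is the usual model for lower bounds on sparse matrix products [13, 19].

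Run such an algorithm with indeterminates as values. The run defines a computation directed acyclic graph (CDAG), with a vertex for each input value, each constant and each executed operation. A value that is computed twice gets two vertices. We assume that each output is the result of an operation, multiplying by $1$ if necessary. Every vertex computes a polynomial with nonnegative coefficients, so no monomial is ever cancelled.

Our lower bounds apply to every CDAG that computes (1). They hold even if all relations are known in advance and only the values are unknown.

### 1.3 Previous Work

Hong and Kung [11] and Irony, Toledo and Tiskin [15] bounded the communication of classical matrix multiplication by cutting the computation into segments. Ballard, Demmel, Holtz and Schwartz [3] related the cost of a segment to the small-set expansion of the CDAG, and used this to treat Strassen's algorithm.

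For full joins ($F=V$), Koutris, Beame and Suciu [18] proved a lower bound of $\Omega(N/p^{1/\rho^*})$, where $\rho^*$ is the fractional edge cover number. It is attained for binary relations [17] and for acyclic joins [12], but not for all joins [12]. The best general algorithm, due to Frisk, Fan and Koutris [7], has load $\tilde O(N/p^{1/\kappa})$, where $\kappa$ is their reduced quasi vertex-cover number.

Queries with projections were left as an open question in [18, footnote 1]. Optimal semiring algorithms are known for one sparse matrix product, sequentially [19] and in parallel [13]. Hu and Yi [13] also give output-sensitive upper bounds for tree-shaped queries. Fan, Koutris and Zhao [5] study the *size* of semiring circuits for general queries. We know of no earlier result that determines the communication cost of general queries with $F\ne V$, even for $F=\emptyset$.

### 1.4 Communication Costs of Sum-Product Queries

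We first define the exponent. Call a set of variables *covered* if it is contained in an edge. For $S\subseteq V$, let $E_S$ be the family of inclusion-maximal sets among the traces $e\cap S$. For $U\subseteq S$, let $\Gamma_S(U)$ be the set of variables of $S\setminus U$ that share an edge with a variable of $U$.

**Definition 1.1.** A nonempty set $U\subseteq S\setminus F$ is *detachable* from $S$ if $\Gamma_S(U)$ is covered and $U\cup\Gamma_S(U)\ne S$. A nonempty set $S$ is a *core* if no set is detachable from it.

The set $S$ is *closed* if $F\cap S$ is covered, and *open* otherwise. Put $Z_S=S$ in the first case and $Z_S=F\cap S$ in the second. Define

$$
\tau(S)=\min\Big\{\sum_{v\in Z_S}w_v\ :\ w\ge0,\ \sum_{v\in e\cap Z_S}w_v\ge1\ \text{ for all }e\in E_S\Big\},
\qquad
\lambda=\max_{S\text{ a core}}\tau(S).
$$

Here $\tau(S)=\infty$ if some member of $E_S$ misses $Z_S$, and we read $1/\infty$ as $0$. Every single variable is a core, so $\lambda\ge1$.

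Informally, a detachable set can be summed out without creating a table larger than the input. In an open core the output may be too large to communicate, so only free variables can be used to divide the work. When $F=V$, the parameter $\lambda$ reduces to the $\kappa$ of [7]. Our subject is the case $F\neq V$.

#### 1.4.1 Upper bound

**Theorem 1.2.** *For every query there is an $\varepsilon>0$ with the following property. For $p\le N^\varepsilon$, a randomized semiring algorithm evaluates any instance of size $N$, with probability at least $1-1/N$, in $O(\log p)$ rounds and at bandwidth cost*

$$
O\Big(\frac{N}{p^{1/\lambda}}\cdot\log^{O(1)}p\Big).
$$

*For each fixed $\xi>0$, cost $O(N/p^{1/\lambda-\xi})$ is attained in $O(1)$ rounds.*

*If $\lambda<\infty$, the expected sequential cost is $O\big((N/M)^\lambda M\log^{O(1)}N\big)$ for every $M$ between a suitable constant and $N$.*

#### 1.4.2 Lower bound

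**Theorem 1.3 (Main Theorem).** *For every query there is an $\varepsilon>0$ with the following property. For every large $N$ there is an instance of size $N$ on which every semiring algorithm with $p\le N^{\varepsilon}$ processors has bandwidth cost*

$$
\Omega\Big(\frac{N}{p^{1/\lambda}}\Big).
$$

**Theorem 1.4.** *For every query there are $\varepsilon,c>0$ with the following property. For large $N$ and $N^{1-\varepsilon}\le M\le cN$, every sequential semiring algorithm has worst-case cost $\Omega((N/M)^\lambda M)$ if $\lambda<\infty$, and $\Omega(N^{1+\varepsilon})$ if $\lambda=\infty$.*

Randomization does not help. The hard instance is fixed, and the proofs apply to every run that is correct on it.

### 1.5 The Expansion Approach

We take from [3] the partition argument: if every small part of a CDAG has a large boundary, then every implementation communicates much. Our proof of expansion resembles the one in [3], which follows the density of a set down a recursion tree and compares each node with its children.

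In [3] the CDAG is given. Here the algorithm chooses it, so the expansion must be built into the instance. We need an instance with two properties. Partial sums should be too numerous to be worth sending. A small set of tuples should also generate only as many terms as it would if the variables were independent. Independent variables do not suffice for a general query, since they may make some relations much larger than others.

We obtain both properties from chains of subspaces, a standard source of high-dimensional expanders [4]. There is one random chain for each edge $e$, and it is shared by the variables *outside* $e$. Each edge then sees all chains but one, whereas an uncovered set sees all of them.

Several other ingredients are known. Exchanging subtrees of parse trees goes back to Jerrum and Snir [16] and is applied to queries in [5]. Our main lemma is an approximate form of Finner's inequality [6], and other product-space inequalities were carried over to high-dimensional expanders in [2, 9]. The algorithm combines elimination along an edge [10, 21] with HyperCube hashing [1]. As in [7], it changes the vertex cover whenever a variable becomes heavy.

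### 1.6 Paper organization

Section 2 defines the notions of expansion that we use. Section 3 bounds communication in terms of them. Section 4 constructs the hard instance and proves Theorems 1.3 and 1.4. Section 5 proves Theorem 1.2, and Section 6 gives examples and open problems.

## 2. Preliminaries

In Sections 2–4 we fix a core $S=\{1,\dots,s\}$ and write $\mathcal E=E_S$, $r=|\mathcal E|$ and $\tau=\tau(S)$. We number the variables so that $Z=Z_S$ is an initial segment. No member of $\mathcal E$ contains another. Except where stated, we assume $r\ge2$.

### 2.1 Expanding distributions

Let $X=(X_1,\dots,X_s)$ be a random vector with finite support $\Omega$.

**Definition 2.1.** The vector $X$ is *$(N,\delta,c_1)$-expanding* if the following hold.

- **(E1)** For each $e\in\mathcal E$, the vector $X_e$ is uniform on a set $R_e$ with $c_1N\le|R_e|\le N$.
- **(E2)** For each uncovered $A\subseteq S$, every value of $X_A$ has probability at most $N^{-1-\delta}$.
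- **(E3)** For each $v$, conditionally on any value of $X_{<v}$, every real function $g$ of $X_{>v}$ satisfies
$$\operatorname{Var}\big(\mathbb E[g\mid X_v]\big)\le N^{-\delta}\operatorname{Var}(g).$$

Property (E3) says that, once $X_{<v}$ is fixed, the weighted bipartite graph between $X_v$ and $X_{>v}$ is a spectral expander.

The vector $X$ defines an instance of size $N$. Give the variables outside $S$ a constant value, and let the relation of each $e\in E$ be the projection of $\Omega$ to $e\cap S$. Identify each member of $\mathcal E$ with one edge of $E$ having that trace, and set the values of all other relations to $1$. Each $x\in\Omega$ then contributes the monomial $\prod_{e\in\mathcal E}z_{e,x_e}$ to $\mathrm{out}(x_F)$.

### 2.2 Expansion of small sets

A *box* is a family $B=(B_e)_{e\in\mathcal E}$ with $B_e\subseteq R_e$. It *serves* a value $y$ of $X_Z$ if

$$
\Pr[X_e\in B_e\mid X_Z=y]\ge\tfrac12\qquad\text{for all }e\in\mathcal E .
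$$

If $S$ is closed then $Z=S$, and this simply means that $y_e\in B_e$ for all $e$.

Let $\phi(\beta)$ be the largest probability that $X_Z$ is served by a box with $|B_e|\le\beta|R_e|$ for all $e$. A small value of $\phi$ means that any substantial share of the work touches many tuples.

### 2.3 Subspaces

We use two standard facts about $\mathbb F_q^n$. The second is proved in Appendix A.

**Fact 2.2.** *The number of $i$-dimensional subspaces lies between $q^{i(n-i)}$ and $4q^{i(n-i)}$.*

**Fact 2.3.** *Let $1\le i\le n-2$, and let $U\subset W$ be a uniformly random pair of subspaces of dimensions $i$ and $i+1$. Every function $g$ of $W$ satisfies $\operatorname{Var}(\mathbb E[g\mid U])\le\operatorname{Var}(g)/q$.*

## 3. Communication Cost and Expansion

### 3.1 The partition argument

Partition the operation vertices of a CDAG into parts. A *read operand* of a part is an input vertex, or an operation vertex of another part, that has an edge into the part. A *$(P,L)$-partition* has at most $P$ parts, each with at most $L$ read operands. We take $L$ to be a positive integer.

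**Claim 3.1.** *A parallel run of bandwidth cost at most $L$ gives a $(p,L)$-partition. A sequential run of cost $IO$ gives a $(\lfloor IO/M\rfloor+1,\,2M)$-partition.*

*Proof.* In the parallel case, group the operations by processor. Each read operand was held initially or received.

In the sequential case, cut the run after every $M$ transfers. A read operand of a segment was either in fast memory when the segment began or was loaded during it. ∎

### 3.2 What a vertex can carry

Fix a CDAG for the instance defined by an expanding vector $X$. A *parse tree* of an output is obtained by unfolding the CDAG from that output, keeping both operands of each product and one operand of each sum. Since nothing cancels, the monomials of the output are exactly the monomials of its parse trees.

For each $x\in\Omega$, fix a parse tree of $\mathrm{out}(x_F)$ that produces the monomial of $x$. The *type* of a node of this tree is the set $T\subseteq\mathcal E$ of edges whose input values lie at or below it. Write $V(T)$ for the union of the edges in $T$, and define the *interface*

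$$
I(T)=V(T)\cap\big(F\cup V(\mathcal E\setminus T)\big).
$$

**Claim 3.2.** *Suppose that a vertex $g$ occurs in the trees of $x$ and $x'$. Then it has the same type $T$ in both, and $x_{I(T)}=x'_{I(T)}$.*

*Proof.* In the tree of $x$, replace the subtree at $g$ by the subtree at $g$ from the tree of $x'$. The result is a parse tree of $\mathrm{out}(x_F)$. Its monomial therefore has exactly one factor for each edge of $\mathcal E$, so the two types are equal.

The tuples indexing these factors must also agree with one another and with $x_F$. They come from $x'$ on $T$ and from $x$ on $\mathcal E\setminus T$. Hence $x$ and $x'$ agree on $I(T)$. ∎

Thus every vertex that occurs in some tree has a type $T$ and a *key*, namely the common value of $x_{I(T)}$. We ignore vertices of empty type. Call a vertex *wide* if its interface is uncovered. In a core there are very few other possibilities.

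**Claim 3.3.** *Let $T\neq\emptyset$, and suppose that $I(T)$ is covered. Then one of the following holds.*

- *(a) $T=\{f\}$ and $I(T)=f$ for some $f\in\mathcal E$.*
- *(b) $S$ is closed. Moreover, either $T=\mathcal E$, or $T=\mathcal E\setminus\{f\}$ and $I(T)=f$ for some $f\in\mathcal E$.*

*Every singleton $T$ satisfies (a).*

*Proof.* Choose $f\in\mathcal E$ containing $I(T)$, and put $U=V(T)\setminus I(T)$. The set $U$ has no free variable and meets only edges of $T$. Hence $\Gamma_S(U)\subseteq I(T)\subseteq f$. Since $S$ is a core, either $U=\emptyset$ or $U\cup\Gamma_S(U)=S$.

If $U=\emptyset$, then $V(T)=I(T)\subseteq f$. No member of $\mathcal E$ contains another, so (a) holds.

Suppose that $U\cup\Gamma_S(U)=S$. Then $F\cap S\subseteq\Gamma_S(U)\subseteq f$, so $S$ is closed. Any edge outside $T$ misses $U$, so it lies in $\Gamma_S(U)\subseteq I(T)\subseteq f$. Such an edge must equal $f$, and then $I(T)=f$. This gives (b).

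Finally, let $T=\{e\}$. Its interface lies in $e$ and is covered. Also $U\cup\Gamma_S(U)\subseteq e\ne S$, because $r\ge2$. So $U=\emptyset$. ∎

Call a vertex a *tuple vertex* if its type satisfies (a), and a *sum vertex* if its type satisfies (b) but not (a). Input vertices are tuple vertices.

### 3.3 Expansion and communication cost

**Lemma 3.4.** *If a CDAG for the instance has a $(P,L)$-partition, then*

$$
P\ \ge\ \min\left\{\frac{N^{1+\delta}}{4L},\ \frac{1}{4\,\phi\big(2L/(c_1N)\big)}\right\}.
$$

*Proof.* Assume that $PL\le N^{1+\delta}/4$. Call $x\in\Omega$ *good* if its tree contains no wide vertex that is a read operand of some part. By Claim 3.2 and (E2), a given wide vertex occurs in the tree of $X$ with probability at most $N^{-1-\delta}$. There are at most $PL$ read operands, so $\Pr[X\text{ is good}]\ge3/4$.

For a part $j$, let $B^j_e$ be the set of keys of its read operands of type $\{e\}$. These keys are tuples of $R_e$, and $|B^j_e|\le L$.

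We use the following observation. Start from a node of type $T$ that lies in part $j$, and descend along every branch until the branch first leaves part $j$. The nodes of nonempty type reached in this way are read operands of $j$, and their types partition $T$.

*Suppose that $S$ is open.* Let $x$ be good, and let $j$ be the part that contains the output vertex for $x_F$. Descend from the root. The nodes reached are not wide, and there are no sum vertices, so they are all tuple vertices. Thus $x_e\in B^j_e$ for every $e$.

The part $j$ depends only on $y=x_Z$. Hence $B^j$ serves $y$ whenever $\Pr[X\text{ is good}\mid X_Z=y]\ge1/2$. By Markov's inequality, such values $y$ have total probability at least $1/2$.

*Suppose that $S$ is closed.* Let $x$ be good. In its tree, mark the root and every sum vertex that is a read operand of some part. Choose a marked node $g$ with no marked node strictly below it. This is an operation vertex, say of part $j$, and we let $T$ be its type.

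Descending from $g$ reaches only tuple vertices, so $x_e\in B^j_e$ for all $e\in T$. If $T\ne\mathcal E$, then $T=\mathcal E\setminus\{f\}$ for some $f$. In that case $g$ is a read operand of another part, and its key is the missing tuple $x_f$.

For each $j$, divide the vertices of part $j$ that are read by other parts into groups of size at most $L$. Use as few groups as possible, but at least one. There are at most $P+PL/L=2P$ groups in total. For each group, form a box from $B^j$ by adding to $B^j_f$ the keys of the group's sum vertices of type $\mathcal E\setminus\{f\}$, for every $f$. Every good $x$ is served by one of these boxes.

In both cases we have at most $2P$ boxes, each with at most $2L$ tuples per relation. Together they serve $X_Z$ with probability at least $1/2$. By (E1), $2P\,\phi(2L/(c_1N))\ge1/2$. ∎

## 4. Expansion Properties of the Subspace Instance

### 4.1 The construction

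Fix an integer $a>s$ and, for each $e\in\mathcal E$, a power of two $q_e$. These are chosen below. Independently for each $e$, choose a uniformly random chain of subspaces

$$
(U^e_v)_{v\in S\setminus e}\quad\text{in }\mathbb F_{q_e}^{2a},\qquad \dim U^e_v=a+v,\qquad U^e_v\subset U^e_{v'}\ \text{ for }v<v'.
$$

The value of variable $v$ is the list

$$
X_v=(U^e_v)_{e\in\mathcal E,\ v\notin e}.
$$

**Lemma 4.1.** *There are $a,\delta,c_1>0$, depending only on the query, such that for every large $N$ some choice of the $q_e$ makes $X$ an $(N,\delta,c_1)$-expanding vector.*

*Proof.* **Sizes.** For a nonempty set $A=\{v_1<\dots<v_\ell\}\subseteq S$, put $d_0=0$ and $d_i=a+v_i$, and define

$$
D(A)=\sum_{i=1}^{\ell}(d_i-d_{i-1})(2a-d_i).
$$

Put $D(\emptyset)=0$. By Fact 2.2, the number of chains in $\mathbb F_q^{2a}$ with dimensions $d_1,\dots,d_\ell$ lies between $q^{D(A)}$ and $4^sq^{D(A)}$. The first term of $D(A)$ is $a^2-v_1^2$, and the remaining terms sum to at most $sa$. Hence

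$$
D(A)/a^2\to1\quad\text{as }a\to\infty,\qquad\text{for every nonempty }A. \tag{2}
$$

The general linear group acts transitively on chains with given dimensions. So, for every $A\subseteq S$, the vector $X_A$ is uniform on its support. The size of this support lies between

$$
\prod_{e}q_e^{D(A\setminus e)}\qquad\text{and}\qquad4^{sr}\prod_{e}q_e^{D(A\setminus e)}. \tag{3}
$$

Consider the following linear system in unknowns $t_e$:

$$
\sum_{e\in\mathcal E}t_e\,\frac{D(f\setminus e)}{a^2}=1\qquad(f\in\mathcal E).
$$

We have $f\setminus e=\emptyset$ exactly when $e=f$. By (2), the matrix of the system tends to the matrix with zeros on the diagonal and ones elsewhere. This limit is invertible, since $r\ge2$, and its solution is $t_e=1/(r-1)$.

If $A$ is uncovered, then $A\setminus e\neq\emptyset$ for every $e$, so $\sum_et_eD(A\setminus e)/a^2$ tends to $r/(r-1)$. Fix $a$ so large that all $t_e$ are positive and all these sums are at least $1+1/r$.

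Let $q_e$ be the largest power of two not exceeding $4^{-sr}N^{t_e/a^2}$. By (3), each $X_f$ with $f\in\mathcal E$ takes between $c_1N$ and $N$ values, for a constant $c_1>0$. Each $X_A$ with $A$ uncovered takes $\Omega(N^{1+1/r})$ values. Put

$$
\delta=\tfrac12\min\{1/r,\ \min_e t_e/a^2\}.
$$

For large $N$, properties (E1) and (E2) hold, and $q_e\ge N^\delta$ for all $e$.

**Expansion.** Condition on $X_{<v}$. The chains remain independent. Let $Y_e$ be the contribution of chain $e$ to $X_v$, and let $Y'_e$ be its contribution to $X_{>v}$. Let $K_e$ be the operator $g\mapsto\mathbb E[g(Y'_e)\mid Y_e]$. We claim that its norm on functions of mean zero is at most $q_e^{-1/2}$.

This is clear if either contribution is empty. Otherwise, pass to the quotient by the largest subspace of chain $e$ that is already fixed, or by the zero space if there is none. The rest of the chain is uniform in this quotient.

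Choose a subspace $W$ of dimension $\dim Y_e+1$ uniformly between $Y_e$ and the first member of $Y'_e$. Then $(Y_e,W)$ is a uniform nested pair, and $Y_e$ and $Y'_e$ are independent given $W$. So $K_e$ factors through the operator of Fact 2.3, and the claim follows.

The operator $g\mapsto\mathbb E[g\mid X_v]$ is the tensor product of the $K_e$. Each factor fixes the constants and preserves the mean. On functions of mean zero, the product therefore has norm at most $\max_eq_e^{-1/2}\le N^{-\delta/2}$, as in [20]. This proves (E3). ∎

### 4.2 The main lemma and the lower bounds

**Lemma 4.2 (Main Lemma).** *If $X$ is $(N,\delta,c_1)$-expanding and $0<\beta<2^{-s-2}$, then*

$$
\phi(\beta)\le(2^{s+2}\beta)^{\tau}+\frac{sr}{\beta N^{\delta}} .
$$

*The first term is zero when $\tau=\infty$.*

We deduce the lower bounds first and prove the lemma in Section 4.3.

**Corollary 4.3.** *For every query there are $\delta>0$ and $0<c<1$ with the following property. For every large $N$ there is an instance of size $N$ such that every $(P,L)$-partition of every CDAG for it, with $L\le cN$, satisfies*

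$$
P\ \ge\ c\cdot\min\left\{\Big(\frac NL\Big)^{\lambda},\ \frac{L}{N^{1-\delta}}\right\}. \tag{4}
$$

*Proof.* Choose a core $S$ with $\tau(S)=\lambda$.

If $r=1$, then $\lambda=1$. Let one variable take $N$ values and keep the others constant. Some relation then has $N$ input vertices, all of which affect an output and so are read operands. Hence $PL\ge N$.

If $r\ge2$, use the instance from Lemma 4.1. Apply Lemma 3.4, and then Lemma 4.2 with $\beta=2L/(c_1N)$. The term $N^{1+\delta}/(4L)$ is at least $L/(4N^{1-\delta})$, so (4) follows. ∎

*Proof of Theorem 1.3.* Let $p\le N^{\delta/3}$ and $L=\lfloor cN/(2p^{1/\lambda})\rfloor$. Since $\lambda\ge1$, we have $c(N/L)^\lambda\ge2p$. We also have $cL/N^{1-\delta}=\Omega(N^\delta/p)$, which exceeds $p$ for large $N$. By (4), no $(p,L)$-partition exists. By Claim 3.1, the bandwidth cost exceeds $L$. ∎

*Proof of Theorem 1.4.* Apply (4) with $L=2M$ and $P=\lfloor IO/M\rfloor+1$.

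If $\lambda<\infty$, take $\varepsilon=\delta/(\lambda+1)$. Then $M/N^{1-\delta}\ge N^{\lambda\varepsilon}\ge(N/M)^\lambda$, so $P=\Omega((N/M)^\lambda)$. When $M/N$ is below a suitable constant we have $P\ge2$, and hence $IO\ge PM/2$.

If $\lambda=\infty$, take $\varepsilon=\delta/3$. Then $IO=\Omega(M^2/N^{1-\delta})=\Omega(N^{1+\varepsilon})$. ∎

### 4.3 Estimating the expansion

*Proof of Lemma 4.2.* Fix a box $B$ with $|B_e|\le\beta|R_e|$ for all $e$, and let $h=|Z|$. Consider the tree whose nodes at depth $v$ are the values of $(X_1,\dots,X_v)$, for $0\le v\le h$. The vector $X$ selects a path from the root to a leaf. The density of $B_e$ at depth $v$ of this path is

$$
\sigma_e^{v}=\Pr[X_e\in B_e\mid X_1,\dots,X_v].
$$

The density at a node is the average of the densities at its children. At the root all densities are at most $\beta$, and at a served leaf they are all at least $1/2$. We show that a density rarely rises except at the variables of its own edge, and then bound how fast the densities can rise together.

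Say that the path *jumps* at step $v$ if $\sigma_e^v>\sigma_e^{v-1}+\beta$ for some $e$ with $v\notin e$.

**Claim 4.4 (Homogeneity between levels).** *The path jumps at some step with probability at most $sr/(\beta N^\delta)$.*

*Proof.* Let $v\notin e$. Given $X_{<v}$, the indicator of $X_e\in B_e$ is a function of $X_{>v}$, and its variance is at most $\sigma_e^{v-1}$. By (E3) and Chebyshev's inequality,

$$
\Pr\big[\sigma_e^v>\sigma_e^{v-1}+\beta\ \big|\ X_{<v}\big]\le\frac{\sigma_e^{v-1}}{\beta^2N^{\delta}}.
$$

Now use $\mathbb E\,\sigma_e^{v-1}\le\beta$ and sum over $v$ and $e$. ∎

Choose weights $u_e\ge0$ such that $\sum_{e\ni v}u_e\le1$ for every $v\in Z$, and write $|u|=\sum_eu_e$. Define

$$
\Phi_v=\prod_{e\in\mathcal E}(\sigma_e^v+\beta)^{u_e}.
$$

Let $A_v$ be the event that the path does not jump in steps $1,\dots,v$.

**Claim 4.5.** *For $1\le v\le h$, we have $\mathbb E[\Phi_v\mathbf 1_{A_v}]\le2^{|u|}\,\mathbb E[\Phi_{v-1}\mathbf 1_{A_{v-1}}]$.*

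*Proof.* On $A_v$, each edge $e$ with $v\notin e$ satisfies $\sigma_e^v+\beta\le2(\sigma_e^{v-1}+\beta)$. The edges containing $v$ have total weight at most $1$, so Hölder's inequality gives

$$
\mathbb E\Big[\prod_{e\ni v}(\sigma_e^v+\beta)^{u_e}\ \Big|\ X_{<v}\Big]\le\prod_{e\ni v}(\sigma_e^{v-1}+\beta)^{u_e}.
$$

The event $A_{v-1}$ contains $A_v$ and is determined by $X_{<v}$. Combining the two estimates proves the claim. ∎

Since $\Phi_0\le(2\beta)^{|u|}$, Claim 4.5 gives $\mathbb E[\Phi_h\mathbf 1_{A_h}]\le(2^{s+1}\beta)^{|u|}$. At a served leaf, $\Phi_h\ge2^{-|u|}$. Markov's inequality and Claim 4.4 now yield

$$
\Pr[B\text{ serves }X_Z]\le(2^{s+2}\beta)^{|u|}+\frac{sr}{\beta N^\delta}.
$$

By linear programming duality, the supremum of $|u|$ over all admissible weights is $\tau$. This includes the case $\tau=\infty$. ∎

## 5. Attaining the Bounds

If $\lambda=\infty$, sending the whole instance to one processor proves the parallel bound of Theorem 1.2. We therefore assume that $\lambda<\infty$.

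### 5.1 A recursive algorithm

Fix a rational optimal solution $w$ for each core, and let $D_0$ be a common denominator of all their entries. Let $K\ge2$ be a power of $2^{D_0}$, and let $1\le L\le N$ be a target size. Put

$$
t=\lceil\log_K(N/L)\rceil+1,\qquad \eta=\frac1{2t},\qquad \theta=\frac{\eta^2}{2kmK^{\lambda+1}},\qquad n_j=L\Big(\frac K{1+\eta}\Big)^j .
$$

Since $(1+\eta)^t<2\le K$, we have $n_t\ge N$.

A *call* $(S,F',j)$ evaluates (1) for a query with variables $S$, edges $E_S$ and free variables $F'$, on relations of size at most $n_j$. The first call is $(V,F,t)$. We maintain the following invariant:

$$
F\cap S\subseteq F'\subseteq S,\qquad\text{and}\qquad F'=F\cap S\ \text{ unless }F'\text{ is covered.}
$$

A call is *closed* if $F'$ is covered, and *open* otherwise. A closed call has at most $n_j$ outputs. It returns them to its parent if the parent is closed or needs them in Step 1 below. All other outputs are final and are emitted.

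Whenever the variables of one relation are among those of another, we *absorb* the first into the second. That is, we multiply matching values and discard the unmatched tuples of the second relation. Absorption does not increase any size.

A call with $j=0$ or $S=\emptyset$ is a *leaf*. It has $O(L)$ tuples and is evaluated locally. Every other call proceeds as follows.

**Step 1 (Detach).** Suppose that some $U$ is detachable from $S$, with $F'$ in place of $F$. Write $\Gamma=\Gamma_S(U)$, and choose $f\in E_S$ containing $\Gamma$.

First make the call $(U\cup\Gamma,\Gamma,j)$. Its relations are those that meet $U$, together with the projection of $R_f$ to $\Gamma$ with all values equal to $1$. It returns a relation on $\Gamma$ of size at most $n_j$.

Then make the call $(S\setminus U,F',j)$, on this returned relation and the relations that miss $U$. By distributivity, its output is the required output, and the call ends.

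The edges of both children are as required after absorption. Indeed, an edge that misses $U$ has its trace on $U\cup\Gamma$ inside $\Gamma$. An edge that meets $U$ has its trace on $S\setminus U$ inside $\Gamma$. Finally, $\Gamma$ lies inside a trace of $f$ on each side.

If Step 1 does not apply, we carry out Steps 2 and 3. They rely on the following claim.

**Claim 5.1.** *If Step 1 does not apply, then $S$ is a core. Moreover, $S$ is closed if and only if the call is closed.*

*Proof.* For an open call $F'=F\cap S$, and both statements are immediate. For a closed call, $F\cap S\subseteq F'$ is covered, so $S$ is closed.

Suppose that in a closed call some $U$ is detachable from $S$ with respect to $F$. Put $U'=S\setminus(U\cup\Gamma_S(U))$, which is nonempty. No edge meets both $U$ and $U'$, so the covered set $F'$ misses one of them. Since $\Gamma_S(U')\subseteq\Gamma_S(U)$, that set is detachable with respect to $F'$. Then Step 1 applies, a contradiction. ∎

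**Step 2 (Fix heavy values).** A value of a variable $v\in Z_S$ is *heavy* if it occurs in more than $\theta n_j$ tuples of some relation. There are at most $G=km/\theta$ pairs consisting of a variable and a heavy value.

For each such pair $(v,b)$, keep the tuples that are consistent with $x_v=b$ and contain no heavy value of an earlier variable of $Z_S$. Remove the variable $v$, and make the call $(S\setminus\{v\},F'\setminus\{v\},j)$.

**Step 3 (Hash).** Delete all tuples that contain a heavy value. Hash the values of each $v\in Z_S$ into $K^{w_v}$ classes. The hash functions are pairwise independent, and are chosen independently for different variables.

A *cell* is a choice of one class for each $v\in Z_S$. There are $K^{\tau(S)}\le K^\lambda$ cells. For each cell, make the call $(S,F',j-1)$ on the tuples consistent with it.

The children from Steps 2 and 3 partition the join. A closed call adds up their outputs by key, after restoring the fixed values. In an open call we have $Z_S=F'$, so the children have disjoint sets of outputs and nothing needs to be added. All three steps preserve the invariant.

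**Claim 5.2.** *With probability at least $1/2$, every relation in every cell has at most $n_{j-1}$ tuples.*

*Proof.* Fix a relation $R_e$ and a cell, and let $Y$ be the number of tuples of $R_e$ in that cell. Each tuple falls there with probability at most $1/K$, because $\sum_{v\in e\cap Z_S}w_v\ge1$. Hence $\mathbb EY\le n_j/K$.

Two tuples fall there independently unless they share the value of a variable in $Z_S$. Each tuple shares such a value with at most $k\theta n_j$ tuples. Hence $\operatorname{Var}Y\le k\theta n_j^2/K$. By Chebyshev's inequality,

$$
\Pr\big[Y>(1+\eta)n_j/K\big]\le\frac{k\theta K}{\eta^2}=\frac1{2mK^\lambda}.
$$

A union bound over relations and cells completes the proof. ∎

We check the sizes and use only hash functions that pass this check.

### 5.2 The communication cost

Let $W(s,j)$ be the largest possible sum of the size bounds $n_{j'}$ over a call with $|S|\le s$ at level $j$ and all its descendants. We have $W(s,0)\le L$ and $W(0,j)\le n_j$. Since $G\ge2$,

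$$
W(s,j)\le n_j+G\cdot W(s-1,j)+K^\lambda\,W(s,j-1).
$$

Also $n_j\le LK^{\lambda j}$. Induction, using $(j+1)^{s-1}+j^s\le(j+1)^s$, gives $W(s,j)\le LK^{\lambda j}(2G(j+1))^s$. The total volume of the recursion is therefore

$$
W=W(k,t)\le(Kt)^{O(1)}\cdot L\,(N/L)^\lambda. \tag{5}
$$

There are at most $W/L$ calls.

*Proof of Theorem 1.2.* **Parallel case.** We use the following standard primitives [8, 14]. If $n\ge p^2$ records are spread evenly over $p$ processors, then they can be sorted, summed by key, and matched by key against a table with distinct keys. Each primitive takes $O(1)$ rounds and $O(n/p)$ words per processor.

Take $L=\lceil N/p^{1/\lambda}\rceil$ and $K=O(p)$. By (5), $W\le(Kt)^{O(1)}pL$. Tag every record with its call, and advance all active calls together in *phases*.

Absorption, projection, counting degrees and adding outputs each take $O(1)$ primitives. A record is copied to at most $G+K^\lambda$ children, after which the records are rebalanced by sorting. Leaves are assigned to processors in round-robin order. One phase thus costs $O((G+K^\lambda)W/p+L)$ words per processor.

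Each call tests $O(\log N)$ choices of hash functions at once. By Claim 5.2, all calls find a valid choice with probability at least $1-1/N$. The lists of calls, heavy values, hash seeds and local cell counts take $p^{O(1)}\log N$ words in total, and we send them to every processor. This is at most $L$ when $p\le N^\varepsilon$ and $\varepsilon$ is small enough.

The two children in Step 1 run one after the other, while those in Steps 2 and 3 run concurrently. So the number of phases satisfies

$$
T(s,j)\le O(1)+\max\{2T(s-1,j),\ T(s,j-1)\},
$$

which gives $T(k,t)=O(2^kt)$. The algorithm uses $O(t)$ rounds and has bandwidth cost $(Kt)^{O(1)}L$.

Taking $K=2^{D_0}$ gives $t=O(\log p)$ and the first bound. Taking $K$ to be about a sufficiently small fixed power of $p$ gives $t=O(1)$ and the second.

**Sequential case.** Take $K=2^{D_0}$, and let $L$ be a small constant fraction of $M$. A leaf fits in fast memory. It can be evaluated there by nested loops with the free variables outermost, using $O(1)$ extra words.

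Any other call at level $j$ performs an expected constant number of sorts on $O((G+K^\lambda)n_j)$ records. Running the recursion depth first therefore costs $W\log^{O(1)}N$ in expectation, and (5) gives the stated bound. ∎

## 6. Conclusions and Open Problems

We have determined the worst-case parallel communication cost of every sum-product query in the semiring model, for $p\le N^\varepsilon$ and up to a factor polylogarithmic in $p$. For queries with finite $\lambda$, the same exponent governs the sequential cost when the fast memory is large.

### 6.1 Examples

In the table, every factor is an arbitrary sparse table with at most $N$ entries.

| Computation | $\lambda$ | Parallel cost, up to logarithms |
|---|---|---|
| Matrix product $\sum_jA_{ij}B_{jk}$ | $2$ | $N/p^{1/2}$, as in [13] |
| Masked product $\sum_jC_{ik}A_{ij}B_{jk}$ | $3/2$ | $N/p^{2/3}$ |
| Tensor kernel $\sum_{j,k}T_{ijk}B_{jl}C_{kl}$ | $2$ | $N/p^{1/2}$ |
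| Triple product $\sum_{j,k}A_{ij}B_{jk}C_{kl}$ | $\infty$ | $N$ |
| Trace of a product of $\ell\ge3$ matrices | $\ell/2$ | $N/p^{2/\ell}$ |
| Sum over a triangulated $\ell$-gon, with one matrix on each side and diagonal | $3/2$ | $N/p^{2/3}$ |

In the first five rows, $V$ itself is a core that attains the maximum. In the fourth row this core is open, and the edge $\{j,k\}$ has no free variable. In the last row, any set of at least four variables contains a vertex of degree at most two whose neighborhood is covered. That vertex is detachable, so the largest cores are triangles.

The last two rows show how much the value of aggregation varies. Listing all matches of either pattern costs $\tilde\Theta(N/p^{2/\ell})$ [17, 18]. Summing over them saves nothing for the cycle, but it removes the dependence of the exponent on $\ell$ for the triangulated polygon.

### 6.2 Other ranges of parameters

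The constant $\varepsilon$ depends on the query and is small in our construction. With many more processors, or much less memory, sending the partial sums at wide vertices may become worthwhile. We have not determined the cost in that range. We also have no matching sequential upper bound when $\lambda=\infty$.

It remains open to remove the logarithmic factors from Theorem 1.2, and to attain the exact exponent in a constant number of rounds.

### 6.3 Other algorithms

Claim 3.2 depends on the absence of cancellation. Our lower bounds therefore do not cover algorithms that subtract, or algorithms that exploit identities special to the Boolean semiring. It would be interesting to know whether fast matrix multiplication can improve on the exponent $\lambda$ for the instances of Section 4.

## References

1. F. Afrati and J. Ullman. Optimizing joins in a map-reduce environment. *EDBT*, 2010.
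2. M. Bafna, M. Hopkins, T. Kaufman and S. Lovett. Hypercontractivity on high dimensional expanders: a local-to-global approach for higher moments. arXiv:2111.09444.
3. G. Ballard, J. Demmel, O. Holtz and O. Schwartz. Graph expansion and communication costs of fast matrix multiplication. *SPAA*, 2011; *J. ACM* 59, 2012.
4. I. Dinur and T. Kaufman. High dimensional expanders imply agreement expanders. *FOCS*, 2017.
5. A. Fan, P. Koutris and H. Zhao. Tight bounds of circuits for sum-product queries. *PODS*, 2024.
6. H. Finner. A generalization of Hölder's inequality and some probability inequalities. *Ann. Probab.* 20, 1992.
7. S. Frisk, A. Fan and P. Koutris. $\kappa$-Join: combining vertex covers for parallel joins. arXiv:2603.10177, 2026.
8. M. Goodrich. Communication-efficient parallel sorting. *SIAM J. Comput.* 29, 1999.
9. T. Gur, N. Lifshitz and S. Liu. Hypercontractivity on high dimensional expanders: approximate Efron–Stein decompositions for $\varepsilon$-product spaces. arXiv:2111.09375.
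10. M. Gyssens, P. Jeavons and D. Cohen. Decomposing constraint satisfaction problems using database techniques. *Artificial Intelligence* 66, 1994.
11. J.-W. Hong and H. T. Kung. I/O complexity: the red-blue pebble game. *STOC*, 1981.
12. X. Hu. Cover or pack: new upper and lower bounds for massively parallel joins. *PODS*, 2021.
13. X. Hu and K. Yi. Parallel algorithms for sparse matrix multiplication and join-aggregate queries. *PODS*, 2020.
14. X. Hu, K. Yi and Y. Tao. Output-optimal massively parallel algorithms for similarity joins. *ACM Trans. Database Syst.* 44, 2019.
15. D. Irony, S. Toledo and A. Tiskin. Communication lower bounds for distributed-memory matrix multiplication. *J. Parallel Distrib. Comput.* 64, 2004.
16. M. Jerrum and M. Snir. Some exact complexity results for straight-line computations over semirings. *J. ACM* 29, 1982.
17. B. Ketsman, D. Suciu and Y. Tao. A near-optimal parallel algorithm for joining binary relations. arXiv:2011.14482.
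18. P. Koutris, P. Beame and D. Suciu. Worst-case optimal algorithms for parallel query processing. *ICDT*, 2016; arXiv:1604.01848.
19. R. Pagh and M. Stöckel. The input/output complexity of sparse matrix multiplication. *ESA*, 2014.
20. H. Witsenhausen. On sequences of pairs of dependent random variables. *SIAM J. Appl. Math.* 28, 1975.
21. M. Yannakakis. Algorithms for acyclic database schemes. *VLDB*, 1981.

## Appendix A. Expansion of Subspace Inclusion

We include the standard proof of Fact 2.3. Write $[i]=(q^i-1)/(q-1)$. Let $A_i$ be the inclusion matrix whose rows are the $(i+1)$-dimensional subspaces of $\mathbb F_q^n$ and whose columns are the $i$-dimensional subspaces.

Two distinct $i$-dimensional subspaces lie in a common $(i+1)$-dimensional subspace exactly when they contain a common $(i-1)$-dimensional subspace. Both are then unique. Comparing diagonal entries gives

$$
A_i^{\mathsf T}A_i=A_{i-1}A_{i-1}^{\mathsf T}+\big([n-i]-[i]\big)I .
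$$

Both $A_i$ and its transpose map constant vectors to constant vectors. They therefore have the same squared norm $\mu_i$ on the vectors orthogonal to the constants, and $\mu_0=0$. The identity above gives $\mu_i=\mu_{i-1}+[n-i]-[i]$, so by induction

$$
\mu_i=q\,[i]\,[n-i-1].
$$

On constant vectors the squared norm is $[i+1][n-i]$. The ratio of the two variances in Fact 2.3 is thus at most

$$
\frac{q\,[i]\,[n-i-1]}{[i+1]\,[n-i]}\le\frac1q,
$$

since $q[j]\le[j+1]$ for every $j$. ∎
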